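# The number of generators of a graded licci ideal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a homogeneous licci ideal of height $c$ containing a regular sequence of degrees $\delta_1,\dots,\delta_{c-1}$ has at most $1+\delta_1+\dots+\delta_{c-1}$ generators. The bound is sharp and answers a question of Huneke from 1984. We prove the conjecture of Huneke, Polini and Ulrich that squarefree monomial licci ideals are of linear type. We also prove their conjecture that the largest last shift bounds the number of generators for all monomial ideals, all equigenerated ideals, and all ideals of height at most four. The ground field is arbitrary.

## 1. Introduction

Let $S$ be a standard graded polynomial ring over a field $K$, with homogeneous maximal ideal $\mathfrak m$. A homogeneous ideal $I$ of height $c$ is *licci* if $I_{\mathfrak m}$ is in the linkage class of a complete intersection. Let $\mu(I)$ be its minimal number of generators, and let $a_1\le a_2\le\cdots$ be their degrees. Let $T(I)=c+\operatorname{reg}(S/I)$ be the largest last shift in the minimal free resolution of $S/I$.

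Huneke, Polini and Ulrich [HPU1, Conjectures 1.1 and 1.2] conjectured the following for licci $I$.

* **(C1)** If $I$ is a squarefree monomial ideal, then $\mu(I)\le\dim S$.
* **(C2)** In general, $\mu(I)\le T(I)$.

Earlier, Huneke [H2] asked whether equigenerated Gorenstein licci ideals satisfy
$$\mu(I)\le (c-1)a_1+1.\tag{H}$$

**Previous results.** In [HPU1], (C2) is proved in height two, for Gorenstein ideals of height three, and for ideals containing a maximal regular sequence of quadrics. Both (C2) and (H) are proved there for equigenerated ideals whose shifts in homological degree $i$ exceed $(i-1)a_1$ for $2\le i\le c$. This covers nearly pure resolutions and equigenerated Gorenstein monomial ideals.

In [HPU2], (C2) is proved for ideals containing $\mathfrak m^3$, and for monomial ideals containing a monomial regular sequence of length $c$. Proposition 2.2 there is Theorem A below for $\mathfrak m$-primary monomial ideals. The conjectures also hold for several classified families, including the Koszul licci ideals of [MMM]; see [HPU1].

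**New results.** Let $\delta_l$ be the least $a$ such that the forms in $I$ of degree at most $a$ generate an ideal of height at least $l$.

**Theorem A.** *Every homogeneous licci ideal of height $c\geq2$ satisfies*
$$\mu(I)\le 1+\delta_1+\dots+\delta_{c-1}.$$
*In particular, (H) holds for all equigenerated licci ideals, Gorenstein or not.*

**Theorem B.** *Let $I$ be a homogeneous licci ideal of height $c\ge2$. Then $\mu(I)\le T(I)$ in each of the following cases:*

1. *$I$ is a monomial ideal;*
2. *$c\le4$;*
3. *$\delta_l=a_l$ for all $l\le c-2$, as happens when $I$ is equigenerated or contains a regular sequence of $c$ quadrics.*

*Moreover, for every $c\ge4$, with no further hypothesis, $\mu(I)-c\le(c-3)\operatorname{reg}(S/I)$.*

**Corollary C.** *Conjecture (C1) is true. Every squarefree monomial licci ideal is of linear type and has a Cohen–Macaulay Rees algebra.*

We do not prove (C2) for arbitrary ideals of height at least five, nor the local Conjecture 1.3 of [HPU1].

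Theorem A is sharp for every degree sequence. In $K[X_1,\dots,X_c]$, start with $\mathfrak b=(X_1,\dots,X_{c-1})$ and $I=\mathfrak m$. Repeatedly raise one exponent in $\mathfrak b$ by one and replace $I$ by $\mathfrak b+X_cI$. Each step is a basic double link and increases $\mu(I)$ by one.

**Method and credit.** The connection between linkage and T-shaped Kac–Moody groups, including the numbers $\lambda_i$ below, is due to Guerrieri, Ni and Weyman [GNW1, GNW2]. They classify licci ideals of height three in characteristic zero and conjecture a classification in general. We need only an existence statement, but in a graded form and in every height and characteristic. We prove it in Section 4, using generic links in the spirit of [HU2]. The main new step is Proposition 3. The reflection argument in Lemma 1 is modelled on the theory of rigid local systems [Ka, Si].

For $c=2$, the Hilbert–Burch theorem gives $\mu(I)\le a_1+1\le T(I)$. From now on, $c\ge3$ and $m=c-1$.

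## 2. A root system and two modules

We use standard facts on symmetrizable Kac–Moody algebras [K] and on their groups over fields [M].

Fix $q\ge2$ and put $\nu=m+q$. Let $\mathcal L$ be the lattice of vectors $v=(\epsilon;x;y)\in\mathbb Z^m\times\mathbb Z^q\times\mathbb Z^q$ with $\sum x_i=\sum y_j=:\kappa$. Give it the form
$$(v,v)=\sum\epsilon_l^2+\sum x_i^2+\sum y_j^2-\kappa^2.$$
Writing $e_i$ for unit vectors, put
$$u_l=u'_l=(-e_l;0;0)\quad(l\le m),\qquad u_{m+i}=(0;e_i;e_1),\qquad u'_{m+j}=(0;e_1;e_j).$$
Then $u_c=u'_c$, and the distinct vectors in this list form a basis of $\mathcal L$. Each of the families $(u_i)$ and $(u'_i)$ is orthonormal.

The vectors $\alpha_i=u_{i+1}-u_i$ and $\alpha'_i=u'_{i+1}-u'_i$ are the simple roots of a T-shaped diagram with central node $\alpha_m=\alpha'_m$. Let $\mathfrak g$ be its Kac–Moody algebra over $\mathbb Q$, with Chevalley generators $E_\alpha,F_\alpha$. The Weyl group $W$ acts on $\mathcal L$ by reflections. It contains all permutations within each of the blocks $\epsilon,x,y$.

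Define
$$k(v)=\sum_{j\ge2}y_j,\qquad \lambda_i(v)=k(v)+(v,u_i)\quad(1\le i\le\nu).$$
Thus $\lambda_{m+i}=x_i$. We call $k$ the *level*; on roots it is the coefficient of $\alpha'_c$. The group $\mathfrak S_\nu$ generated by the reflections in the $\alpha_i$ preserves $k$ and permutes the $\lambda_i$. Expanding in the basis gives
$$v=\sum_i\lambda_i(v)u_i-\sum_{j\ge2}y_j\,(u_1+\dots+u_c-u'_{m+j}).\tag{1}$$

### The module $V$

Let $V$ be the irreducible integrable module with lowest weight $(u_1,\cdot)$. We label its weights by elements of $\mathcal L$, starting from $u_1$. The weights in $Wu_1$ are called *extremal*. We use four facts.

* **(F1)** A weight of $V$ has all $\lambda_i,y_j\ge0$. It satisfies $\sum\epsilon_l=\kappa-1$ and $\sum\lambda_i=mk+1$.
* **(F2)** A root satisfies $\sum\epsilon_l=\kappa$. If $\kappa>0$, all its coordinates are nonnegative. If $\kappa=0$, it is a difference of two unit vectors. If $k>0$, all its $\lambda_i$ are nonnegative.
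* **(F3)** If $u$ is extremal, then $(u,u)=1$ and $(u,v)\le0$ for every weight $v\ne u$.
* **(F4)** If $u$ is extremal and $\beta$ is a real root, then $(u,\beta)\,x_i(\beta)\le x_i(u)$.

For the inequalities in (F1) and (F2), a permutation turns the number in question into the coefficient of an end node, in $v-u_1$ or in a positive root. For (F3), take $u=u_1$ and note that $v-u_1$ involves $\alpha_1$. Fact (F4) is (F1) for $s_\beta u$.

For extremal $u$, let $\operatorname{Inv}(u)$ be the set of positive roots $\beta$ with $(u,\beta)>0$. It is a finite set of real roots.

### The module $U$

Let $U$ be the irreducible integrable module with lowest weight $-\lambda_\nu$. We regard its weights as linear functions on $\mathcal L$. Its level zero part has a basis $\eta_1,\dots,\eta_\nu$ of weights $-\lambda_1,\dots,-\lambda_\nu$. As an $\mathfrak{sl}_\nu$-module, this part is dual to the level zero part of $V$.

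For extremal $u$, the *$u$-depth* of a vector of weight $\varphi$ is $-\varphi(u)$. **Depths are nonnegative.** Indeed, by $W$-invariance we may take $u=u_1$, and then the depth is the coefficient of $\alpha_1$ in $\varphi+\lambda_\nu$.

### Points

Let $V_{\mathbb Z}$ be the divided power lattice generated by a lowest vector $v_1$. Let $v_u$ generate its weight space of extremal weight $u$. For a positive real root $\beta$, let $F_\beta\in\mathfrak g_{-\beta}$ be a Weyl conjugate of a Chevalley generator.

A *point* over a ring $R$ is an image of $v_1$ under the group generated by the operators $\exp(tE_\alpha)$ and $\exp(tF_\alpha)$, $t\in R$, on $V_{\mathbb Z}\otimes R$. Let $f_i(p)$ and $f'_i(p)$ be the coordinates of a point $p$ of weights $u_i$ and $u'_i$. We use the bases $v_{i+1}=E_{\alpha_i}v_i$ and $v'_{i+1}=E_{\alpha'_i}v'_i$, with $v'_1=v_1$.

Over a field, the Birkhoff decomposition shows that the weights occurring in a point $p$ have a least element $u(p)$, which is extremal. Also, if
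$$p=\prod_{\beta\in\operatorname{Inv}(u)}\exp(t_\beta F_\beta)\,v_u\tag{2}$$
and some $t_\beta\neq0$, then $u(p)<u$. This holds because (2) parametrizes a Bruhat cell injectively.

## 3. Counting roots

**Lemma 1.** *A real root with $\kappa>0$ and $\epsilon_1=\rho\ge2$ has at most $2\rho+2$ coordinates $x_i$ equal to $1$.*

*Proof.* Take a counterexample with $\kappa$ minimal. Let $\hat\epsilon,\hat x,\hat y$ be the largest entries of the three blocks, and put $t=\hat\epsilon+\hat x+\hat y-\kappa$. Since the norm is $2$,
$$\sum\epsilon_l(\hat\epsilon-\epsilon_l)+\sum x_i(\hat x-x_i)+\sum y_j(\hat y-y_j)=t\kappa-2.\tag{3}$$
Hence $t\ge1$. Reflection in the root $(e_l;e_i;e_j)$ subtracts $\epsilon_l+x_i+y_j-\kappa$ from $\epsilon_l,x_i,y_j$ and $\kappa$. The result still has several entries equal to $1$. By (F2), it therefore has $\kappa>0$ and nonnegative entries. In particular $t\le\hat x$.

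Suppose $\hat x\ge2$. Minimality gives $\epsilon_l+\hat x+\hat y\le\kappa$ for $l\ge2$. Thus $\hat\epsilon=\rho$, and $\epsilon_l\le\rho-t$ for $l\geq2$. The first sum in (3) is then at least $t(\kappa-\rho)$. So $(2\rho+3)(\hat x-1)<t\rho\le\hat x\rho$, which is false.

Hence $\hat x=t=1$ and $\hat\epsilon+\hat y=\kappa\ge2\rho+3$. If $\hat\epsilon=\rho$, the entries of $y$ other than one largest entry add up to $\rho$. Then (3) gives $\rho(\kappa-2\rho)\le\kappa-2$, that is, $\kappa\le2\rho+2$, a contradiction.

So $\hat\epsilon>\rho$. Reflecting at the largest entries preserves $\epsilon_1$ and removes exactly one $1$ from $x$. Minimality forces $\kappa=2\rho+3$, and the right side of (3) is $2\rho+1$. The term $l=1$ shows $\hat\epsilon\le\rho+2$.

If $\hat\epsilon=\rho+2$, the nonzero entries of $\epsilon$ are $\rho,\rho+2,1$, and the first sum is $3\rho+1$. If $\hat\epsilon=\rho+1$, the first sum exceeds $\rho$ and the third is at least $\rho+1$. Both cases contradict (3). ∎

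**Lemma 2.** *Let $u$ be extremal, let $\rho\ge2$, and suppose that $J=\{i:x_i(u)=\rho\}$ has at least five elements. Consider the real roots $\beta$ with $(u,\beta)=\rho$ and $x_i(\beta)\ge0$ for all $i\in J$. Put $J_\beta=\{i\in J:x_i(\beta)\ne0\}$, and call $\beta$ full if $J_\beta=J$. Then:*

1. *if $\beta$ is not full, $|J_\beta|\le2$;*
2. *at most one root is full;*
3. *if a full root exists, $|J|\le2\rho+2$.*

*Proof.* By (F4), $x_i(\beta)=1$ for $i\in J_\beta$. Put $w=s_\beta u=u-\rho\beta$.

Let $\beta'\ne\beta$ be another such root, with $s=|J_\beta\cap J_{\beta'}|>0$. We claim that
$$(\beta,\beta')=1\quad\text{and}\quad s\le2.\tag{4}$$
By (F3), $(w,s_{\beta'}u)=1-2\rho^2+\rho^2(\beta,\beta')\le0$, so $(\beta,\beta')\le1$. Applying (F4) to $w$, $\beta'$ and a common index gives $(w,\beta')=\rho-\rho(\beta,\beta')\le0$. Hence $(\beta,\beta')=1$ and $(w,\beta')=0$.

Now work in the Lorentzian space with independent coordinates $\epsilon,x,y,\kappa$. Let $A$ be $\beta'$ with the $s$ common coordinates replaced by zero. Let $B=\beta-\beta'+\rho w$, which vanishes in those coordinates. Then
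$$(A,A)=2-s,\qquad(B,B)=2-\rho^2,\qquad(A,B)=-1.$$
If $s\ge3$, the reverse Cauchy–Schwarz inequality gives $1\ge(s-2)(\rho^2-2)\ge2$. This contradiction proves (4), and part 2 follows.

Permutations of $J$ fix $u$. If $3\le|J_\beta|\le|J|-2$, exchange two indices of $J_\beta$ with two of $J\setminus J_\beta$. The resulting $\beta'$ has $s>0$ and $(\beta,\beta')=0$. If $|J_\beta|=|J|-1$, one exchange gives $s=|J|-2\ge3$. Both contradict (4), which proves part 1.

Finally let $\beta$ be full, and permute so that $J$ is a final segment of $\{1,\dots,q\}$. Since $x_i(w)=0$ on $J$, the simple roots occurring in $w-u_1$ have zero $J$-coordinates. A product $\pi$ of their reflections takes $w$ to $u_1$. Then $\pi\beta$ has $x_i=1$ on $J$, and $\epsilon_1(\pi\beta)=-(w,\beta)=\rho$. It has $\kappa>0$ by (F2), so Lemma 1 gives part 3. ∎

Let $u$ be extremal and let $\Sigma\subseteq\operatorname{Inv}(u)$ be an ordered subset. Take variables $\sigma_\beta$ of multidegree $\beta$, and put
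$$g=\prod_{\beta\in\Sigma}\exp(\sigma_\beta F_\beta),\qquad \tilde f_i=f_i(gv_u)\in\mathbb Z[\sigma].\tag{5}$$
Then $\tilde f_i$ has multidegree $u-u_i$. The function $r(\beta)=(u,\beta)$ defines a positive grading of $\mathbb Z[\sigma]$. For a weight vector $\eta\in U$,
$$\text{the coefficient of $\eta_i$ in $g\eta$ has $r$-degree }\lambda_i(u)-(u\text{-depth of }\eta).\tag{6}$$

**Proposition 3.** *Suppose that $x_i(\beta)\ge0$ for all $i$ and all $\beta\in\Sigma$, and that $(\tilde f_1,\dots,\tilde f_m)$ has height $m$ in $\mathbb Q[\sigma]$. Let $n\ge1$ be the number of $i$ with $x_i(u)>0$. Then $\sum_{l\le m}(u-u_l)$ is a sum of at least $n+m-1$ elements of $\Sigma$, with repetition allowed.*

*Proof.* Let $\rho$ be the least positive $x_i(u)$. Put $J=\{i:x_i(u)=\rho\}$ and $n_0=|J|$. Fix $i_0\in J$ and let $\Sigma'=\{\beta\in\Sigma:x_{i_0}(\beta)>0\}$. By (F4), $r\le\rho$ on $\Sigma'$.

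*Step 1: a nonzero determinant.* Let $b$ be the column $(\tilde f_1,\dots,\tilde f_m)$. Its entries have degree $\rho$ in the nonnegative grading given by $x_{i_0}$. Over the field of rational functions in the variables outside $\Sigma'$, they form a regular sequence of positive degree. They are therefore algebraically independent over that field. So the columns $\partial_\beta b=\partial b/\partial\sigma_\beta$, for $\beta\in\Sigma'$, have rank $m$.

By Euler's identity $\rho b=\sum_{\Sigma'}x_{i_0}(\beta)\sigma_\beta\partial_\beta b$, any one of these columns lies in the span of $b$ and the others. Hence there are distinct $\beta_1,\dots,\beta_{m-1}\in\Sigma'$ with
$$\theta=\det(b,\partial_{\beta_1}b,\dots,\partial_{\beta_{m-1}}b)\ne0,$$
and they can be chosen to avoid any one prescribed root. If Lemma 2 applies, we choose them so that none is full.

Fix a monomial of $\theta$. Let $\mathcal M$ be the multiset consisting of the roots of its factors together with $\beta_1,\dots,\beta_{m-1}$. The sum of $\mathcal M$ is $\sum_{l\le m}(u-u_l)$. In particular,
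$$\sum_{\mathcal M}r=\sum_ix_i(u)+m-1,\qquad \sum_{\mathcal M}x_i=m\,x_i(u).\tag{7}$$
We must show that $|\mathcal M|\ge n+m-1$.

*Step 2: for every $z\ge\rho$,*
$$\sum_{\mathcal M}\min(r,z)\ge\sum_i\min(x_i(u),z)+m-1.\tag{8}$$

For $\beta\in\Sigma'$ we have $\partial_\beta g=g\sum_\gamma c_{\beta\gamma}F_\gamma$, where $c_{\beta\gamma}\in\mathbb Q[\sigma]$ has multidegree $\gamma-\beta$. Each $\gamma$ that occurs lies in $\operatorname{Inv}(u)$ and has $x_{i_0}(\gamma)>0$, so $r(\gamma)\le\rho$. Thus $c_{\beta\gamma}$ involves only variables with $r\le\rho$. It follows that $\theta$ is a combination, with coefficients in such variables, of polynomials
$$\theta_w=\text{the coefficient of }v_1\wedge\dots\wedge v_m\text{ in }gw,\qquad w\in\textstyle\bigwedge^mV.$$

The vectors $v_1\wedge\dots\wedge v_m\in\bigwedge^mV$ and $\eta_{m+1}\wedge\dots\wedge\eta_\nu\in\bigwedge^qU$ span the lowest weight spaces. Both weights equal $-\kappa$ on the root lattice. By complete reducibility [K, Theorem 10.7], there is a graded map $\bigwedge^mV\to\bigwedge^qU$ that commutes with all $E_\alpha,F_\alpha$ and sends the first vector to the second.

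So $\theta_w$ is a linear combination of $q\times q$ minors of the matrix of $g$ on $U$, taken in the rows $\eta_{m+1},\dots,\eta_\nu$. By (6), each of its monomials factors as $N_1\cdots N_q$ with $r(N_i)\le x_i(u)$. Writing $a^+=\max(a,0)$, we obtain
$$\sum_{\mathcal M}(r-z)^+\le\sum_i(x_i(u)-z)^+.$$
Subtracting this from the first equation in (7) gives (8).

*Step 3: the count.* Suppose $|\mathcal M|\le n+m-2$. With $z=\rho$, inequality (8) gives
$$\sum_{\mathcal M}(\rho-r)^+\le(m-2)(\rho-1)-1.\tag{9}$$
Hence $\rho\ge2$, and at least two of $\beta_1,\dots,\beta_{m-1}$ have $r\ge2$.

Let $\bar x(\beta)$ be the mean of the $x_i(\beta)$ over $i\in J$, and put $\Delta=(\rho+1-r)^+-\bar x$. By (F4), $\bar x\le\lfloor\rho/r\rfloor$. Therefore $\Delta\ge0$ on $\Sigma$, and $\Delta\ge1$ when $2\le r<\rho$. By (7), $\sum_{\mathcal M}\bar x=m\rho$. So (8) with $z=\rho+1$ gives
$$\sum_{\mathcal M}\Delta\le n_0-2\rho-1.\tag{10}$$

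Thus $n_0\ge5$, and Lemma 2 applies. A root with $r=\rho$ that is not full has $\bar x\le2/n_0$ and $\Delta\ge1-2/n_0>1/2$. The two $\beta_a$ with $r\ge2$ are not full, so they contribute more than $1$ to (10). Hence $n_0\ge2\rho+3$, and by Lemma 2 no root is full.

Consequently every $\beta\in\Sigma$ satisfies
$$\bar x\le\frac{\rho}{\rho-1}(\rho-r)^++\frac{2}{n_0-2}\,\Delta.$$
For $r<\rho$ this follows from $r(\rho-r)\ge\rho-1$. For $r=\rho$ it follows from $\bar x\le2/n_0$. For $r>\rho$ we have $\bar x=0$. Summing over $\mathcal M$ and using (9) and (10) gives $m\rho<(m-2)\rho+2$, which is false. ∎

## 4. Linkage and points

A *frame* over a ring $R$ is a pair $\Phi=(f,f')$ of columns of length $\nu$ such that:

* their first $c$ entries agree and form a weak regular sequence, generating an ideal $\mathfrak a$ (the unit ideal is allowed);
* $(f)(f')\subseteq\mathfrak a$.

The frame is *exact* if $(f')=\mathfrak a:(f)$ and $(f)=\mathfrak a:(f')$. Two frames are *equivalent* if their corresponding columns differ by invertible lower triangular matrices.

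Let $H^c(f)$ be the $c$-th cohomology of the Koszul complex $(\bigwedge R^\nu,f\wedge-)$. There are standard natural isomorphisms
$$\operatorname{Ext}^c_R(R/(f),R)\cong H^c(f)\cong(\mathfrak a:(f))/\mathfrak a.\tag{11}$$
The second takes the coefficient of $e_1\wedge\dots\wedge e_c$. So $f'_{c+1},\dots,f'_\nu$ represent classes in $H^c(f)$.

Let $M\in GL_\nu(R)$ be such that $Mf$ begins with a weak regular sequence of length $c$. Transporting these classes by $\bigwedge^cM$ gives a frame with first column $Mf$, well defined up to equivalence. We call this a *move*. Moves on the primed side are defined symmetrically. A move by a lower triangular matrix is an equivalence.

Over a regular local ring, moves preserve exactness. Indeed, in an exact frame $(f)$ is the unit ideal or is unmixed of height $c$, so linking it twice by the same complete intersection returns it.

**Points give frames.** Level zero of $V$ is the standard $\mathfrak{sl}_\nu$-module. Level one of $\mathfrak g$ consists of $q-1$ copies of $\bigwedge^m\mathbb Q^\nu$. By Pieri's rule and $E_{\alpha'_c}v_1=0$, level one of $V$ consists of $q-1$ copies of $\bigwedge^c\mathbb Q^\nu$, with lowest vectors $v'_{c+1},\dots,v'_\nu$. All these weights are extremal, so the same description holds over $\mathbb Z$.

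A point $p$ thus has level one components $\zeta_j(p)\in\bigwedge^cR^\nu$, for $2\le j\le q$. The coefficient of $e_1\wedge\dots\wedge e_c$ in $\zeta_j(p)$ is $f'_{m+j}(p)$. Moreover,
$$f(p)\wedge\zeta_j(p)=0.$$
It suffices to check this polynomial identity over $\mathbb Q$. There $p\otimes p$ lies in the submodule generated by $v_1\otimes v_1$. Level one of that submodule is a quotient of copies of $\bigwedge^m\otimes\operatorname{Sym}^2$, so it does not contain $\bigwedge^{m+2}$. The identity follows.

Hence $(f(p),f'(p))$ is a frame whenever its first $c$ entries form a weak regular sequence. The root subgroups of the $\alpha_i$ act on such frames by moves, and those of the $\alpha'_i$ act by primed moves. Call a frame *realizable* if it is equivalent to the frame of a point. Over a local ring, $SL_\nu$ is generated by elementary matrices, so moves preserve realizability.

**Lemma 4.** *Let $R$ be regular local, and let $I_0,\dots,I_s=I$ be a chain of links of height $c$, with $I_0$ a complete intersection. If $q>\mu(I_i)$ for all $i$, then every exact frame with $(f)=I$ is realizable.*

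*Proof.* Over a local ring, two generating lists of the same length for a module differ by an invertible matrix. Apply this first to $(f)$ and then to $(f')/\mathfrak a$. It shows that if one exact frame with a given ideal $(f)$ is realizable, then all are. The same holds for $(f')$.

The frame of $v_1$ is exact, with $(f)=(f')=R$. Each consecutive pair in $R,I_0,\dots,I_s$ occurs in an exact frame; for the first pair take $\mathfrak a=I_0$. Proceed along the chain, alternating sides, and start on the side that makes $I$ unprimed. ∎

The next lemma makes a realization homogeneous, although the links need not be homogeneous.

**Lemma 5.** *Let $R$ be graded by a free abelian group $\Gamma$, and let $\mathfrak n$ be a homogeneous prime. Let $R_{(\mathfrak n)}$ be obtained by inverting the homogeneous elements outside $\mathfrak n$. Let $h:\mathcal L\to\Gamma$ be additive, and let $\Phi$ be a frame over $R$ with $f_i,f'_i$ homogeneous of degrees $h(u_i),h(u'_i)$. Suppose a point $p$ realizes $\Phi$ over $R_{\mathfrak n}$, and put $u=u(\bar p)$, where $\bar p$ is the reduction to the residue field. Then:*

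1. *$h(u)$ is the degree of a homogeneous element of $R\setminus\mathfrak n$;*
2. *over $R_{(\mathfrak n)}$, $\Phi$ is equivalent to the frame of a point (2), with $t_\beta$ homogeneous of degree $-h(\beta)$.*

*Proof.* We induct on the height of $u-u_1$. We also prove that the triangular matrices in part 2 can be chosen homogeneous, with $(i,j)$ entries of degrees $h(u_i-u_j+u)$ and $h(u'_i-u'_j+u)$.

If $u=u_1$, then $f_1\notin\mathfrak n$. Take the point $v_1$. Use the matrices with first columns $f$ and $f'$, all diagonal entries $f_1$, and zeros elsewhere.

Otherwise choose a simple root $\alpha$ with $(u,\alpha)>0$. By symmetry assume $\alpha=\alpha_i$. Put $M(t)=\exp(tF_\alpha)\dot s_\alpha$, where the lift $\dot s_\alpha$ of the reflection is chosen so that $M(t)$ acts on level zero by
$$(f_i,f_{i+1})\mapsto(tf_i-f_{i+1},\,f_i).$$
A $2\times2$ computation shows the following. For invertible lower triangular $b$, each of $M(t)b$ and $M(t)^{-1}b$ has the form $b_1M(t_1)$, with $b_1$ invertible lower triangular.

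Adjoin a variable $\tau$ of degree $h(\alpha)$. The column $M(\tau)f$ begins with a weak regular sequence of length $c$. For $i>c$ this is clear. For $i\le c$, the leading coefficient of $\tau f_i-f_{i+1}$ is a nonzerodivisor modulo $f_1,\dots,f_{i-1}$. For $i<c$ we also use that a weak regular pair can be reversed if its second member is a nonzerodivisor.

The move by $M(\tau)$ therefore gives a frame $\Phi_1$ over $R[\tau]$, which we may take homogeneous for $h\circ s_\alpha$. At the prime $(\mathfrak n,\tau)$ it is realized by a point $M(t_1)p$. The only weight of $\bar p$ in $u+\mathbb Z\alpha$ is $u$. So the reduction of $M(t_1)p$ has least weight $s_\alpha u<u$, and induction applies to $\Phi_1$. Setting $\tau=0$ gives part 1.

For part 2, induction gives a point $p_1$ realizing $\Phi_1$, with $M(\tau)f=b\,f(p_1)$. Write $M(\tau)^{-1}b=b_0M(t)$. Here $t=-b_{i+1,i}/b_{i+1,i+1}$ has degree $-h(\alpha)$. Undoing the move shows that $M(t)p_1$ realizes $\Phi$, through homogeneous matrices of the stated degrees. Up to sign this point has the form (2), since $\operatorname{Inv}(u)=\{\alpha\}\cup s_\alpha\operatorname{Inv}(s_\alpha u)$. Now set $\tau=0$. ∎

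## 5. Proof of Theorem A

### A model of $I$

Fix a chain of links from a complete intersection to $I_{\mathfrak m}$, and take $q$ large. Make two choices.

* Let $f_1,\dots,f_\nu$ be minimal homogeneous generators of $I$, with the last one repeated as needed, of degrees $a_1\le\dots\le a_\nu$.
* Let $\zeta_2,\dots,\zeta_q$ be minimal homogeneous generators of $\operatorname{Ext}^c_S(S/I,S)$, with repetitions, of degrees $-s_j$, where $T(I)=s_2\ge\dots\ge s_q$.

If $I$ is monomial, choose all of them multihomogeneous.

Let $R=S[\tau_{li}:l\le c,\ i>l]$, with $\deg\tau_{li}=a_l-a_i$, and let $\mathfrak n=(\mathfrak m,\tau)$. The elements $f_l+\sum_{i>l}\tau_{li}f_i$, for $l\le c$, form a regular sequence. This follows from McCoy's theorem, since $I$ has grade $c$ and the coefficients of each element generate $I$ modulo the preceding elements.

Together with $f_{c+1},\dots,f_\nu$ and the classes $\zeta_j$, these elements define a homogeneous frame $\Phi$. It is exact at $\mathfrak n$, and its degree function is
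$$h(u_i)=a_i,\qquad h(u'_{m+j})=a_1+\dots+a_c-s_j\quad(j\ge2).$$

By Lemma 4, $\Phi$ is realizable over $R_{\mathfrak n}$. Choose a realizing point $p$ with $u=u(\bar p)$ minimal. Write $k=k(u)$ and $\lambda_i=\lambda_i(u)$. Since $R/\mathfrak n=K$, Lemma 5(1) gives $h(u)=0$. By (1),
$$\sum_i\lambda_ia_i=\sum_{j\ge2}y_j(u)s_j\le k\,T(I).\tag{12}$$
In particular $k\ge1$. For monomial $I$, the equality also holds for multidegrees, by Lemma 5(1) for the multigrading.

By minimality of $u$, all $t_\beta$ in Lemma 5(2) vanish modulo $\mathfrak n$. After setting $\tau=0$, they become forms in $\mathfrak m$ of degree $-h(\beta)$. So they vanish outside
$$\Sigma=\{\beta\in\operatorname{Inv}(u):h(\beta)<0\}.$$
By our orderings, $h\ge0$ on every simple root except possibly $\alpha'_c$. Hence every $\beta\in\Sigma$ has positive level, and $\lambda_i(\beta)\ge0$ by (F2).

Define $\tilde f_i$ by (5), and give $\sigma_\beta$ the positive degree $-h(\beta)$. Then $\tilde f_i$ has degree $a_i$. For every $i$, the graded substitution $\sigma_\beta\mapsto t_\beta|_{\tau=0}$ carries $\tilde f_1,\dots,\tilde f_i$ to generators of $(f_1,\dots,f_i)$. It follows that
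$$\operatorname{ht}\,(\tilde f_1,\dots,\tilde f_i)\mathbb Q[\sigma]\ \ge\ \operatorname{ht}\,(\tilde f_1,\dots,\tilde f_i)K[\sigma]\ \ge\ \operatorname{ht}(f_1,\dots,f_i).\tag{13}$$
The first inequality is semicontinuity of Hilbert functions. The second is the affine dimension theorem, applied to the graph of the substitution at the origin.

For $l\le m$, let $d_l$ be the least $a_i$ for which the left side of (13) is at least $l$. Then $d_1=a_1$ and $d_l\le\delta_l$. So the next proposition implies Theorem A.

**Proposition 6.** $\mu(I)\le1+d_1+\dots+d_m$.

*Proof.* Let $n$ be the number of $i$ with $\lambda_i>0$. The function $\lambda_i(\cdot)$ is nonnegative on $\Sigma$, and its value on $u-u_i$ is $\lambda_i-1$. Thus $\tilde f_i=0$ when $\lambda_i=0$, and so $\mu(I)\le n$.

Increase $q$ by $m$. The old module $V$ embeds in the new one, and the $m$ new unprimed coordinates of $gv_u$ are zero. Extend $h$ to the new lattice, with value $d_l+1$ on $u_{\nu+l}$. Now transport $u$, $\Sigma$, $g$ and $h$ by the permutation in $\mathfrak S_{\nu+m}$ that moves these $m$ indices to the front.

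The new $x_i(u)$ is the old $\lambda_i$. The roots of $\Sigma$ have positive level, so they remain positive and have nonnegative $x$-coordinates. The unprimed coordinates of the point become $(0,\dots,0,\pm\tilde f_1,\dots,\pm\tilde f_\nu)$.

For each $l\le m$ and each $i$ with $x_i(u)>0$ and $a_i\le d_l$, adjoin the root $\beta_{li}=u_{m+i}-u_l$ to $\Sigma$. Put its factor on the left of $g$. This root has nonnegative coordinates, and
$$(u,\beta_{li})=x_i(u)>0,\qquad -h(\beta_{li})=d_l+1-a_i\ge1.$$

For $l\le m$, the $l$-th coordinate is now $\sum_{a_i\le d_l}\pm\sigma_{\beta_{li}}\tilde f_i$. It is a generic element of an ideal of height at least $l$, so these $m$ coordinates form a regular sequence. Apply Proposition 3. Since $h(u)=0$ and $-h\ge1$ on the enlarged $\Sigma$, we get
$$\sum_{l\le m}(d_l+1)\ge n+m-1.\qquad∎$$

## 6. Proofs of Theorem B and Corollary C

We return to the model constructed before Proposition 6. For $1\le l\le m-1$, put
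$$C_l=\{i:a_i<d_{l+1}\},\qquad\Lambda_l=\sum_{i\in C_l}\lambda_i.$$
By the definition of $d_{l+1}$ and (13), both $(\tilde f_i:i\in C_l)\mathbb Q[\sigma]$ and $(f_i:i\in C_l)$ have height at most $l$.

**Lemma 7.** *The inequality $\Lambda_l\le lk$ holds in each of these cases:*

* *(a) $|C_l|\le l$;*
* *(b) $I$ is a squarefree monomial ideal;*
* *(c) $l=1$;*
* *(d) $l=m-1$.*

*Proof.* (a) Since $k\geq1$, we have $u\ne u_i$. By (F3), $\lambda_i=k+(u,u_i)\le k$.

(b) The last multigraded shifts are squarefree, by the Taylor resolution. So the multigraded form of (12) gives $\sum_{X\mid f_i}\lambda_i\le k$ for each variable $X$. The $f_i$ with $i\in C_l$ lie in a prime generated by at most $l$ variables. Add the inequalities for those variables.

(c) We may assume $C_1\ne\emptyset$. The $f_i$ with $i\in C_1$ have a common factor $w\in\mathfrak m$. Consider
$$\mathcal S=S[t,wt^{-1}]\subseteq S[t^{\pm1}],$$
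graded by the degree in $t$. It is a free $S$-module. Define $\chi:\mathcal L\to\mathbb Z$ by
$$\chi(u_i)=\begin{cases}-1&i\in C_1,\\0&i\notin C_1,\end{cases}\qquad \chi(u'_j)=1+\chi(u_1+\dots+u_c)\quad(j>c).$$

The elements $t^{\chi(u_i)}f_i$ generate an ideal $\mathcal I$ of $\mathcal S$ with $t\mathcal I\subseteq I\mathcal S\subseteq\mathcal I$. Thus $\mathcal I$ has grade at least $c$. The module $\operatorname{Ext}^c_{\mathcal S}(\mathcal S/\mathcal I,\mathcal S)$ is the submodule of $\operatorname{Ext}^c_{\mathcal S}(\mathcal S/I\mathcal S,\mathcal S)$ annihilated by $\mathcal I$. So it contains the classes $t\zeta_j$.

Repeat the construction of $\Phi$ with these generators and classes, using the variables $\hat\tau_{ji}=t^{\chi(u_j-u_i)}\tau_{ji}$. We obtain a frame over $\mathcal S[\hat\tau]$ that is homogeneous for $\chi$ and becomes equivalent to $\Phi$ when $t$ is inverted.

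The prime $\hat{\mathfrak n}=(\mathfrak m,wt^{-1},\hat\tau)$ has quotient $K[t]$. The map $R_{\mathfrak n}\to\mathcal S[\hat\tau]_{\hat{\mathfrak n}}$ is local, so $p$ realizes the new frame with the same least weight $u$. Lemma 5(1) gives $\chi(u)\ge0$. By (1), $\chi(u)=k-\Lambda_1$.

(d) Let $P$ be a minimal prime of $(\tilde f_i:i\in C_{m-1})\mathbb Q[\sigma]$ of height at most $m-1$. It is multihomogeneous, so $D=\mathbb Q[\sigma]/P$ is a domain, positively graded by $r$. Let $C'$ be the complement of $C_{m-1}$. By (13), the $\tilde f_i$ with $i\in C'$ generate an ideal of height at least two in $D$. The $r$-degree of $\tilde f_i$ is $k+1-\lambda_i$.

Work over the fraction field of $D$. Let $U^0\subseteq U$ be the subspace of $u_1$-depth zero. It is stable under the parabolic subgroup fixing the line of $v_1$. So for a point $p'=g'v_1$, the subspace $g'U^0$ depends only on the line of $p'$.

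We claim that if $f(p')\ne0$, the level zero projection of $g'U^0$ is the hyperplane annihilated by $f(p')$. For $p'=v_1$ this holds, since the projection is spanned by $\eta_2,\dots,\eta_\nu$. In general, the Birkhoff decomposition lets us choose $g'$, up to a scalar, as a positive unipotent element times a lift of a permutation in $\mathfrak S_\nu$. Such an element acts dually on the level zero quotients of $V$ and $U$. This proves the claim.

For $p'=gv_u$, the subspace is spanned by the vectors $g\eta$ with $\eta$ of $u$-depth zero. By the claim and (6), there is a $|C'|\times(|C'|-1)$ matrix over $D$ with the following properties. It has full rank, its columns are syzygies of $(\tilde f_i)_{i\in C'}$, and its row $i$ has $r$-degree $\lambda_i$.

The maximal minor omitting row $i$ is $\pm\psi\tilde f_i$, for a single nonzero homogeneous fraction $\psi$. Comparing degrees gives
$$\deg\psi=\sum_{i\in C'}\lambda_i-k-1.$$
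Since $\psi$ multiplies an ideal of height at least two into $D$, it lies in the normalization of $D$. Hence $\deg\psi\ge0$. As $\sum_i\lambda_i=mk+1$, this says $\Lambda_{m-1}\le(m-1)k$. ∎

**Proof of Theorem B.** For every $i$ we have $a_i\ge d_m-\sum_{l:\,i\in C_l}(d_{l+1}-d_l)$. So (12) gives
$$k\,T(I)\ge(mk+1)d_m-\sum_{l=1}^{m-1}\Lambda_l(d_{l+1}-d_l).\tag{14}$$
If $\Lambda_l\le lk$ for all $l$, then $T(I)>d_1+\dots+d_m$, and Proposition 6 gives $\mu(I)\le T(I)$.

For $c\le4$, parts (c) and (d) of Lemma 7 cover every $l$. In case 3, we have $d_{l+1}\le a_{l+1}$ for $l\le m-2$, so parts (a) and (d) cover every $l$. Part (b) handles squarefree monomial ideals.

For an arbitrary monomial ideal, pass to its polarization, which has the same graded Betti numbers. It is licci, because a chain of links of Cohen–Macaulay ideals lifts along a deformation by lifting the linking sequences [HU1, Lemma 2.12], and a deformation of a complete intersection is a complete intersection.

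Finally let $c\ge4$ be arbitrary. We have $\Lambda_1\le k$ and $\Lambda_l\le\Lambda_{m-1}\le(m-1)k$. Thus (14) gives $T(I)>d_1+(m-2)d_2+d_m$, that is,
$$\operatorname{reg}(S/I)\ge(d_1-1)+(m-2)(d_2-1)+(d_m-1).$$
By Proposition 6,
$$\mu(I)-c\le(d_1-1)+(d_2-1)+(m-2)(d_m-1)\le(c-3)\operatorname{reg}(S/I).\qquad∎$$

**Proof of Corollary C.** Principal ideals are trivial, so let $c\ge2$. The Taylor resolution gives $T(I)\le\dim S$, and Theorem B then gives (C1).

The rest follows as in [HPU1, §1]. Let $P\supseteq I$ be prime, and let $P_0$ be generated by the variables in $P$. Adjoin the other variables to the ground field. Since the licci property localizes, (C1) gives
$$\mu(I_P)=\mu(I_{P_0})\le\operatorname{ht}P_0\le\operatorname{ht}P.$$
Thus $I$ satisfies $G_\infty$. Licci ideals are strongly Cohen–Macaulay [H1, Theorem 1.14]. A strongly Cohen–Macaulay ideal of $S$ satisfying $G_\infty$ is of linear type and has a Cohen–Macaulay Rees algebra [HSV]. ∎
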